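\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pl}{P_{lo}}
\newcommand{\ph}{P_{hi}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\jn}{\langle\nabla\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[A short proof of scattering for 4D energy-critical NLS]%
{A short proof of global well-posedness and scattering for the defocusing
energy-critical nonlinear Schr\"odinger equation in $\R^{1+4}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Ryckman and Visan that finite-energy
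solutions of the defocusing cubic Schr\"odinger equation in $\R\times\R^4$ are
global and obey an $L^6_{t,x}$ bound depending only on the energy. An
interaction Morawetz inequality for the difference of two solutions shows that
an arbitrary solution stays a bounded $L^2_x$ distance from a scattering one.
This permits an induction on energy with a fixed step, with no concentration
compactness and no minimal blowup solution. The resulting bound is a single
tower of exponentials whose height is linear in the energy.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Cauchy problem
\begin{equation}\label{nls}
\begin{cases}
iu_t+\Delta u=F(u):=|u|^2u,\\
u(0,x)=u_0(x),
\end{cases}
\end{equation}
for $u:\R\times\R^4\to\C$. The flow conserves the energy
$$
E(u(t))=\int_{\R^4}\tfrac12|\nabla u(t,x)|^2+\tfrac14|u(t,x)|^4\,dx,
$$
which is finite exactly on $\dot H^1_x(\R^4)\subset L^4_x(\R^4)$. Both the
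equation and the energy are invariant under the scaling
\begin{equation}\label{scaling}
u(t,x)\mapsto \lambda^{-1}u(\lambda^{-2}t,\lambda^{-1}x),
\end{equation}
so the problem is energy-critical.

Local well-posedness and small-data scattering are due to Cazenave and Weissler
\cite{CW}. Large radial data for the defocusing energy-critical equation were
treated by Bourgain \cite{B99}, who introduced induction on energy, by Grillakis
\cite{Gr}, and by Tao \cite{T05}. Colliander, Keel, Staffilani, Takaoka, and Tao
\cite{CKSTT} removed the radial assumption in three dimensions. Ryckman and Visan
\cite{RV} then did so in four dimensions, and Visan \cite{V07} in higher ones.

The shortest proof of the four-dimensional result known to us is that of Visan
\cite{V12}. It starts from the existence of an almost periodic minimal
counterexample \cite{KM,KV}, which rests on a profile decomposition and on
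stability theory. It then proves long-time Strichartz estimates in the manner of
\cite{D12}, excludes a rapid frequency cascade, and excludes a quasi-soliton by a
frequency-localized interaction Morawetz inequality. The work on the focusing
equation by Dodson \cite{D19} and by Su and Zhao \cite{SZ} also begins with an
almost periodic solution.

We prove the main theorem of \cite{RV} directly. Besides textbook inequalities,
the only results we quote are the Strichartz estimates, the fractional product
rule, and local existence for smooth data.

\begin{theorem}\label{main}
Let $E(u_0)<\infty$. Then \eqref{nls} has a unique global solution
$u\in C^0_t\dot H^1_x\cap L^6_{t,x}$, and
\begin{equation}\label{l6}
\int_\R\int_{\R^4}|u(t,x)|^6\,dx\,dt\le C(E(u_0)).
\end{equation}
One may take $C(E)$ to be a tower of exponentials of height $O(1+E)$.
\end{theorem}

\subsection{Outline of the proof of Theorem \ref{main}}
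We measure solutions in the scale-invariant norm
$$
\|u\|_{X(I)}:=\|u\|_{L^3_tL^{12}_x(I\times\R^4)}.
$$
For $E\ge0$, let $M(E)$ be the supremum of $\|u\|_{X(I)}$ over all compact
intervals $I$ and all smooth solutions $u$ on $I$ with $E(u)\le E$. After
collecting some linear estimates in Section~2, we check in Section~3 that it
suffices to bound $M(E)$.

Section~4 contains the main estimate. Any two smooth solutions $u,v$ of energy
at most $E$ satisfy
\begin{equation}\label{preview}
\|u-v\|_{L^\infty_tL^2_x}+\|u-v\|_{L^3_{t,x}}
\le C\bigl(E,\|v\|_X\bigr)\,\|u(t_0)-v(t_0)\|_{L^2_x}.
\end{equation}
No spacetime bound is assumed for $u$, and $u-v$ need not be small. The estimate
comes from the interaction Morawetz inequality, applied to the difference between
$u$ and a smoothed copy of $v$.

The induction is carried out in Section~5. Fix a small absolute constant $\eta$,
suppose $M(E)<\infty$, and let $u$ have energy at most $E+\eta^2/2$. We split
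$u=u_{lo}+u_{hi}$ at the frequency for which
$\max_t\|\nabla u_{hi}(t)\|_{L^2_x}=\eta$. At a time $t_0$ where the maximum is
attained, $u_{lo}(t_0)$ has energy at most $E$, so it launches a solution $v$
with $\|v\|_X\le M(E)$. Now \eqref{preview} and Bernstein's inequality bound
$u_{lo}$ in $X$. Since $u_{hi}$ is small at all times, one application of the
Strichartz inequality then bounds $u$.

The cutoff thus lies at the highest frequency that $u$ reaches, whereas in
\cite{RV,V12} it lies below the lowest. This is why we need no separate argument
to stop energy from moving to high frequencies.

Several ingredients come from earlier work. The interaction Morawetz inequality
is from \cite{CKSTT04}, and we follow its derivation in \cite{CKSTT,RV}. The
closest precedent for Section~4 is the bootstrap in \cite[Section~5]{RV}. In
particular, the idea of converting the Morawetz bound into an $L^3_{t,x}$ bound
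(Lemma~\ref{L:L3}) is due to Ryckman and Visan; we include a proof. Evolving the
low frequencies separately goes back to Bourgain \cite{B98}. Sterbenz and Tataru
\cite{ST}, working on wave maps, truncate the data so as to lower the energy by a
fixed amount and then compare the two evolutions. Morawetz estimates for a
solution minus a random free wave appear in \cite{KMV,DLM,SSW}. The relative
potential energy in Lemma~\ref{L:mor} is familiar from weak--strong uniqueness
\cite{St}, and smallness above a single frequency is used as a uniqueness
criterion in \cite{CHS}. What appears to be new is \eqref{preview} and its use in
the induction.

\subsection{Notation}
We write $\alpha\lesssim\beta$ if $\alpha\le C\beta$ for an absolute constant
$C$. The symbol $C_E$ stands for a quantity of the form $C(1+E)^C$, which may
change from line to line, and $\alpha\lesssim_E\beta$ means $\alpha\le C_E\beta$.
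We abbreviate $\|f\|_{L^p_x(\R^4)}$ to $\|f\|_p$ and put $\jn:=(1-\Delta)^{1/2}$.
A function on $I\times\R^4$ is called \emph{smooth} if it lies in
$C^1(I;H^k_x)$ for every $k$. Solutions are understood in the sense of Duhamel's
formula.

Our frequency cutoffs are given by the heat semigroup. For real $N>0$, let
$$
P_{\le N}:=e^{N^{-2}\Delta},\qquad P_{>N}:=1-P_{\le N},\qquad
\pl:=P_{\le1},\qquad \ph:=P_{>1}.
$$
Since $P_{\le N}$ is convolution with a Gaussian of integral one, it is a
contraction on every $L^p_x$. We also have the Bernstein inequalities
\begin{equation}\label{bern}
\|\pl f\|_q+\|\nabla\pl f\|_q\lesssim\|f\|_p,\qquad
\|P_{>N}f\|_p\lesssim N^{-1}\|\nabla f\|_p
\end{equation}
for $1\le p\le q\le\infty$. The first is Young's inequality, and the second
follows from $\|f-f(\cdot-y)\|_p\le|y|\|\nabla f\|_p$. The symbol $m$ of
$P_{\le N}$ takes values in $[0,1]$, so $m^2+(1-m)^2\le1$. Together with
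$\|P_{\le N}f\|_4\le\|f\|_4$, this gives
\begin{equation}\label{drop}
E(P_{\le N}f)\le E(f)-\tfrac12\|\nabla P_{>N}f\|_2^2.
\end{equation}

\section{Strichartz and product estimates}

We need the following cases of the Strichartz estimates.

\begin{lemma}[Strichartz estimates, \cite{KT}]\label{L:str}
If $iu_t+\Delta u=G_1+G_2$ on $I\times\R^4$ and $t_0\in I$, then
$$
\|u\|_{L^\infty_tL^2_x}+\|u\|_{L^3_{t,x}}+\|u\|_{L^2_tL^4_x}
\lesssim\|u(t_0)\|_2+\|G_1\|_{L^{3/2}_{t,x}}+\|G_2\|_{L^2_tL^{4/3}_x}.
$$
\end{lemma}

Sobolev embedding gives $\|u\|_X\lesssim\|\nabla u\|_{L^3_{t,x}}$, and H\"older's
inequality gives
\begin{align}
\|fgh\|_{L^{3/2}_{t,x}}&\le\|f\|_{L^\infty_tL^2_x}\|g\|_X\|h\|_X,\label{h1}\\
\|fgh\|_{L^{3/2}_{t,x}}&\le\|f\|_{L^3_{t,x}}\|g\|_{L^\infty_tL^4_x}\|h\|_X.\label{h2}
\end{align}
By \eqref{h1} and Lemma~\ref{L:str}, a solution $v$ of energy at most $E$ obeys
\begin{equation}\label{gradv}
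\|\nabla F(v)\|_{L^{3/2}_{t,x}}\lesssim_E\|v\|_X^2,\qquad
\|\nabla v\|_{L^3_{t,x}}\lesssim_E1+\|v\|_X^2.
\end{equation}

\begin{lemma}[Product rule, \cite{KP,GO}]\label{L:prod}
Let $s>0$ and $1<p,p_i,q_i<\infty$ with $\frac1p=\frac1{p_i}+\frac1{q_i}$ for
$i=1,2$. Then, with a constant depending on these exponents,
$$
\|\jn^s(fg)\|_p\lesssim\|\jn^sf\|_{p_1}\|g\|_{q_1}+\|f\|_{p_2}\|\jn^sg\|_{q_2}.
$$
\end{lemma}

Two applications of this lemma give
$\|\jn^sF(f)\|_{3/2}\lesssim\|f\|_{12}^2\|f\|_{H^s_x}$, and hence
\begin{equation}\label{tame}
\|\jn^sF(u)\|_{L^{3/2}_{t,x}}\lesssim\|u\|_X^2\|u\|_{L^\infty_tH^s_x}.
\end{equation}

Finally, complex interpolation of Bessel potential spaces
\cite[Theorem~6.4.5]{BL} yields
\begin{equation}\label{interp}
\|f\|_3^3\lesssim\|\jn^{-1/2}f\|_4^2\,\|f\|_{H^1_x}.
\end{equation}

\section{Local theory}

We recall the classical theory, which rests on the algebra property of
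$H^k_x(\R^4)$ for $k\ge3$; see \cite[Section~3.3]{T06}. Data in
$H^\infty_x:=\bigcap_kH^k_x$ launch a unique smooth solution on a maximal open
interval. This solution conserves energy, and it is global if its $H^3_x$ norm
stays bounded. The next lemma is the standard reduction of Theorem~\ref{main} to
a bound for $M(E)$.

\begin{lemma}[Reduction to an a priori bound]\label{L:red}
Suppose $M(E)<\infty$.
\begin{enumerate}
\item[(i)] Data in $H^\infty_x$ of energy at most $E$ launch a global smooth
solution $u$, and $\|u\|_{X(\R)}\le M(E)$.
\item[(ii)] If $E(u_0)<E$, then \eqref{nls} has a unique global solution
$u\in C^0_t\dot H^1_x\cap L^6_{t,x}$. It conserves energy and satisfies
$\|u\|_{X(\R)}\le M(E)$ and $\|u\|_{L^6_{t,x}}^6\lesssim_EM(E)^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The $X$ norm of $u$ on its maximal interval is at most $M(E)$. We may
therefore cut that interval into finitely many pieces on which $\|u\|_X\le\eps$.
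If $J$ is a compact subinterval of one piece and $t\in J$, then
Lemma~\ref{L:str} and \eqref{tame} give
$$
\|u\|_{L^\infty_tH^3_x(J\times\R^4)}\lesssim\|u(t)\|_{H^3_x}
+\eps^2\|u\|_{L^\infty_tH^3_x(J\times\R^4)}.
$$
Taking $\eps$ small, we see that the $H^3_x$ norm stays bounded, so $u$ is global.

(ii) Let $u,v$ be two of the solutions from (i), and let $J\ni t$ be an interval
on which both have $X$ norm at most $\eps$. On $J$, put
$D:=\|\nabla(u-v)\|_{L^\infty_tL^2_x}+\|u-v\|_X$. From
$$
|\nabla(F(u)-F(v))|\lesssim|u|^2|\nabla(u-v)|+(|u|+|v|)|u-v||\nabla v|,
$$
\eqref{h1}, and Lemma~\ref{L:str}, we get
$D\lesssim\|\nabla(u-v)(t)\|_2+(\eps^2+E^{1/2}\eps)D$. The last term can be
absorbed if $\eps=\eps(E)$ is small, and $\R$ is a union of
$O(1+M(E)^3\eps^{-3})$ such intervals. Thus the map from data to solution is
Lipschitz from $\dot H^1_x$ to $L^\infty_t\dot H^1_x\cap X(\R)$ on the set of
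data in (i).

Now approximate $u_0$ in $\dot H^1_x$ by such data. The corresponding solutions
converge to a solution $u\in C^0_t\dot H^1_x$ which conserves energy and has
$\|u\|_{X(\R)}\le M(E)$. The $L^6_{t,x}$ bound follows from
$\|f\|_6^6\le\|f\|_4^3\|f\|_{12}^3$.

For uniqueness, let $u,v\in C^0_t\dot H^1_x\cap L^6_{t,x}$ be solutions that
agree at some time in a compact interval $J$. On $J$ we have
$F(u)-F(v)\in L^2_tL^{4/3}_x$, so $u-v\in L^3_{t,x}$ by Lemma~\ref{L:str}. The
same lemma gives
$$
\|u-v\|_{L^3_{t,x}}\lesssim
\bigl(\|u\|_{L^6_{t,x}}^2+\|v\|_{L^6_{t,x}}^2\bigr)\|u-v\|_{L^3_{t,x}}.
$$
Hence $u=v$ on $J$ if $J$ is short, and therefore $u=v$ at all times.
\end{proof}

\section{Interaction Morawetz inequality for a difference}

This section is devoted to the following precise form of \eqref{preview}.

\begin{proposition}[$L^2_x$ stability]\label{P:stab}
Let $u$ and $v$ be smooth solutions on a compact interval $I$, both of energy at
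most $E$, and let $t_0\in I$. Then, on $I\times\R^4$,
$$
\|u-v\|_{L^\infty_tL^2_x}+\|u-v\|_{L^3_{t,x}}
\le\exp\bigl(C_E(1+\|v\|_{X(I)}^3)\bigr)\,\|u(t_0)-v(t_0)\|_2 .
$$
\end{proposition}

We begin with two estimates for a general difference equation. Let $w$, $V$, $e$
be smooth functions on $J\times\R^4$, with $J$ compact, such that
\begin{equation}\label{weq}
iw_t+\Delta w=\cN:=F(V+w)-F(V)+e.
\end{equation}
All error terms will be controlled by the single function
\begin{equation}\label{err}
\cE:=|w|\,(|w|+|V|)\,(|V|+|\nabla V|)+|e|+|\nabla e|.
\end{equation}
In particular, expanding the cubic shows that
\begin{equation}\label{NF}
|\cN-F(w)|\lesssim\cE.
\end{equation}
With all spacetime norms taken on $J\times\R^4$, we set
$$
A:=\|w\|_{L^\infty_tH^1_x},\qquad
K:=\bigl\||\nabla|^{-1/2}|w|^2\bigr\|_{L^2_{t,x}}^2,\qquad
Y:=\|w\|_{L^3_{t,x}}.
$$

\subsection{The interaction Morawetz inequality on a background}

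\begin{lemma}[Mass and Morawetz bounds]\label{L:mor}
For any $t_0\in J$,
\begin{align}
\|w\|_{L^\infty_tL^2_x}^2&\lesssim\|w(t_0)\|_2^2+\|w\cE\|_{L^1_{t,x}},\label{mass}\\
K&\lesssim A^4+A^2\|w\cE\|_{L^1_{t,x}}.\label{mor}
\end{align}
\end{lemma}

\begin{proof}
Let $\rho:=|w|^2$ and $p:=\Im(\bar w\nabla w)$. We sum over repeated indices.
Equation \eqref{weq} gives the local laws
\begin{align}
\partial_t\rho&=-2\partial_kp_k+2\Im(\bar w\cN),\label{lawm}\\
\partial_tp_j&=\tfrac12\partial_j\Delta\rho
-2\partial_k\Re(\partial_j\bar w\,\partial_kw)+\{\cN,w\}_j,\label{lawp}
\end{align}
where $\{f,g\}:=\Re(f\nabla\bar g-g\nabla\bar f)$. Since $\bar wF(w)$ is real,
\eqref{NF} implies
\begin{equation}\label{mb}
|\Im(\bar w\cN)|\lesssim|w|\cE.
\end{equation}
Integrating \eqref{lawm} now proves \eqref{mass}.

We next claim that
\begin{equation}\label{pb}
\{\cN,w\}=-\nabla\Pi+R,\qquad\text{where}\quad \Pi\ge-|w|\cE
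\quad\text{and}\quad|R|\lesssim|w|\cE.
\end{equation}
To see this, put $\cN_0:=F(V+w)-F(V)$ and
$$
\Phi:=\tfrac14|V+w|^4-\tfrac14|V|^4-\Re(F(V)\bar w)=\Phi_2+\Phi_3+\Phi_4,
$$
where
$$
\Phi_2=\tfrac12|V|^2|w|^2+\bigl(\Re(V\bar w)\bigr)^2,\qquad
\Phi_3=|w|^2\Re(V\bar w),\qquad\Phi_4=\tfrac14|w|^4.
$$
As a function of $w\in\C=\R^2$, the polynomial $\Phi$ has gradient $\cN_0$, and
$\Phi_k$ is homogeneous of degree $k$. Its gradient in $V$ is
$O(|w|^2(|w|+|V|))$. Euler's identity and the chain rule therefore give
$$
\Re(\cN_0\bar w)=2\Phi_2+3\Phi_3+4\Phi_4,\qquad
\nabla\Phi=\Re(\cN_0\nabla\bar w)+O(|w|\cE).
$$
It follows that
$$
\{\cN_0,w\}=2\Re(\cN_0\nabla\bar w)-\nabla\Re(\cN_0\bar w)
=-\nabla(\Phi_3+2\Phi_4)+O(|w|\cE).
$$
Moreover, $\{e,w\}=\nabla\Re(e\bar w)-2\Re(w\nabla\bar e)$. Thus \eqref{pb}
holds with
$$
\Pi:=\tfrac12|w|^4+|w|^2\Re(V\bar w)-\Re(e\bar w).
$$
The defocusing sign enters here, as it allows us to discard $\frac12|w|^4$.

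Let $a(x):=|x|$, and write $a_j$, $a_{jk}$ for its derivatives. In $\R^4$ we
have $\Delta a=3|x|^{-1}$ and $\Delta^2a=-3|x|^{-3}$. Define
$$
\mathcal M(t):=\iint a_j(x-y)\,p_j(t,x)\,\rho(t,y)\,dx\,dy,
\qquad\text{so that}\qquad|\mathcal M(t)|\le A^4.
$$
We differentiate using \eqref{lawm}, \eqref{lawp}, and \eqref{pb}, and integrate
by parts. This is legitimate because the derivatives of $a$ of orders one to four
are homogeneous of degree in $(-4,0]$, while $\rho$, $p$, $\Pi$,
$\Re(\partial_j\bar w\,\partial_kw)$ and all their derivatives lie in
$L^1_x\cap L^\infty_x$. The result is
\begin{align}
\mathcal M'(t)={}&\frac32\iint\frac{\rho(x)\rho(y)}{|x-y|^3}\,dx\,dy\label{t1}\\
&+2\iint a_{jk}(x-y)\bigl[\Re(\partial_j\bar w\,\partial_kw)(x)\rho(y)
-p_j(x)p_k(y)\bigr]\,dx\,dy\label{t2}\\
&+3\iint\frac{\Pi(x)\rho(y)}{|x-y|}\,dx\,dy\label{t3}\\
&+\iint a_j(x-y)\bigl[R_j(x)\rho(y)+2p_j(x)\Im(\bar w\cN)(y)\bigr]\,dx\,dy.\label{t4}
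\end{align}

The Fourier transform of $|x|^{-3}$ is a positive multiple of $|\xi|^{-1}$, so
the term \eqref{t1} is a positive multiple of $\||\nabla|^{-1/2}\rho\|_2^2$.

The term \eqref{t2} is nonnegative. Indeed, since $a$ is convex,
$|\zeta|_*^2:=a_{jk}(x-y)\bar\zeta_j\zeta_k$ defines a seminorm on $\C^4$, and
$|p|_*\le|w||\nabla w|_*$. By Cauchy--Schwarz,
$$
a_{jk}(x-y)p_j(x)p_k(y)\le
\tfrac12\rho(y)|\nabla w(x)|_*^2+\tfrac12\rho(x)|\nabla w(y)|_*^2,
$$
and the two terms on the right have the same integral because $a_{jk}$ is even.

By Hardy's inequality,
$\int|x-y|^{-1}\rho(y)\,dy\lesssim\|w\|_2\|\nabla w\|_2\le A^2$. We also have
$\|\rho\|_1+\|p\|_1\lesssim A^2$. In view of \eqref{mb} and \eqref{pb}, the terms
\eqref{t3} and \eqref{t4} are therefore bounded below by $-CA^2\|w\cE\|_1$.
Integrating over $J$ proves \eqref{mor}.
\end{proof}

\subsection{Strichartz control from the Morawetz bound}

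\begin{lemma}[$L^3_{t,x}$ bound]\label{L:L3}
We have
\begin{equation}\label{L3}
Y^3\lesssim A\bigl(A^2+A^2K+\|\cE\|_{L^{3/2}_{t,x}}^2\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Fix a time and a Schwartz function $\phi$. By Lemma~\ref{L:prod} and Sobolev
embedding,
$$
\|\jn^{1/2}(w\phi)\|_2
\lesssim\|\jn^{1/2}w\|_{8/3}\|\phi\|_8+\|w\|_4\|\jn^{1/2}\phi\|_4
\lesssim A\,\|\jn^{1/2}\phi\|_4.
$$
Since
$|\int F(w)\phi\,dx|\le\||\nabla|^{-1/2}|w|^2\|_2\,\|\jn^{1/2}(w\phi)\|_2$,
duality and integration in time give
$$
\|\jn^{-1/2}F(w)\|_{L^2_tL^{4/3}_x}\lesssim AK^{1/2}.
$$
Now apply Lemma~\ref{L:str} to $\jn^{-1/2}w$, with
$G_1=\jn^{-1/2}(\cN-F(w))$ and $G_2=\jn^{-1/2}F(w)$. Using \eqref{NF} and the
boundedness of $\jn^{-1/2}$ on Lebesgue spaces, we obtain
$$
\|\jn^{-1/2}w\|_{L^2_tL^4_x}\lesssim A+AK^{1/2}+\|\cE\|_{L^{3/2}_{t,x}}.
$$
The claim follows from \eqref{interp}.
\end{proof}

\subsection{The error terms}

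\begin{proof}[Proof of Proposition \ref{P:stab}]
We will find $\delta\in(0,1]$ with $\delta^{-1}\lesssim_E1$ such that, whenever
$J=[t_1,t_2]\subset I$ and $\|v\|_{X(J)}\le\delta$,
\begin{equation}\label{step}
\|u-v\|_{L^\infty_tL^2_x(J\times\R^4)}+\|u-v\|_{L^3_{t,x}(J\times\R^4)}
\lesssim_E\|u(t_1)-v(t_1)\|_2.
\end{equation}
This implies the proposition. Indeed, we cut $I$ into
$O(1+\delta^{-3}\|v\|_{X(I)}^3)$ such intervals, with $t_0$ among the endpoints,
and iterate \eqref{step} starting from $t_0$. To the left of $t_0$ we use the
time reversal $u(t)\mapsto\bar u(-t)$.

If $u(t_1)=v(t_1)$, then \eqref{step} holds by uniqueness. Otherwise, note that
the scaling \eqref{scaling} multiplies all three norms in \eqref{step} by
$\lambda$, while preserving the energy and the $X$ norm. We may therefore assume
that $\|u(t_1)-v(t_1)\|_2=1$. Set
$$
V:=\pl v,\qquad w:=u-V=(u-v)+\ph v.
$$
Then $w$ solves \eqref{weq} with
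$$
e=F(V)-\pl F(v)=\bigl[F(V)-F(v)\bigr]+\ph F(v).
$$
By \eqref{bern}, \eqref{gradv}, and conservation of energy, on $J\times\R^4$ we
have
\begin{gather}
\|\ph v\|_{L^\infty_tL^2_x}+\|\ph v\|_{L^3_{t,x}}\lesssim_E1,\label{vhi}\\
\|w(t_1)\|_2+\|\nabla w\|_{L^\infty_tL^2_x}+\|\nabla V\|_{L^\infty_tL^2_x}
\lesssim_E1,\label{wen}\\
\|V\|_X+\|\nabla V\|_X\lesssim\delta.\label{Vsm}
\end{gather}
Since $|F(V)-F(v)|\lesssim|\ph v|(|v|+|V|)^2$, the estimates \eqref{h1} and
\eqref{bern} give
$$
\|e\|_{L^{3/2}_{t,x}}+\|\nabla e\|_{L^{3/2}_{t,x}}
\lesssim\|\ph v\|_{L^\infty_tL^2_x}\,\delta^2
+\|\nabla F(v)\|_{L^{3/2}_{t,x}}+\|\nabla F(V)\|_{L^{3/2}_{t,x}}
\lesssim_E\delta^2.
$$

For $T\in J$, let $A$, $K$, $Y$ now denote the norms of $w$ on
$[t_1,T]\times\R^4$. We estimate the first term in \eqref{err} by \eqref{h2},
using \eqref{wen}, the embedding $\dot H^1_x\subset L^4_x$, and \eqref{Vsm}.
Together with the bound for $e$, this gives, on the same slab,
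$$
\|\cE\|_{L^{3/2}_{t,x}}\lesssim_E\delta(1+Y).
$$
With $B:=1+\delta(1+Y)^2$, H\"older's inequality then yields
$$
\|w\cE\|_{L^1_{t,x}}+\|\cE\|_{L^{3/2}_{t,x}}^2\lesssim_EB.
$$
Inserting this and \eqref{wen} into \eqref{mass}, \eqref{mor}, and \eqref{L3} in
turn, we find
$$
A^2\lesssim_EB,\qquad K\lesssim_EB^2,\qquad Y^3\lesssim_EB^{7/2}.
$$
In particular,
$$
Y\le L\bigl(1+\delta(1+Y)^2\bigr)^2
$$
for some $L=C_E$ that is independent of $\delta\le1$ and of $T$.

Choose $\delta:=(1+5L)^{-2}$. Then $Y\le5L$ implies $B\le2$, and hence $Y\le4L$.
As $Y$ is continuous in $T$ and vanishes at $T=t_1$, we conclude that $Y\le4L$
and $B\le2$ at $T=t_2$. Thus $A+Y\lesssim_E1$ on $J$. Since $u-v=w-\ph v$, this
and \eqref{vhi} prove \eqref{step}.
\end{proof}

\section{The induction argument}

It remains to raise the energy by a fixed amount.

\begin{proposition}[Inductive step]\label{P:ind}
There is an absolute constant $\eta\in(0,1]$ such that, whenever $M(E)<\infty$,
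\begin{equation}\label{rec}
M\bigl(E+\tfrac12\eta^2\bigr)\le\exp\bigl(C_E(1+M(E)^3)\bigr).
\end{equation}
\end{proposition}

The constant $\eta$ is supplied by the following lemma.

\begin{lemma}[Absorbing a small component]\label{L:abs}
There is an absolute constant $\eta\in(0,1]$ with the following property. Let $u$
be a smooth solution on a compact interval $I$ with $E(u)\le E$, and suppose that
$u=u_1+u_2$ with $\|u_2\|_{L^\infty_t\dot H^1_x}\le\eta$. Then
$$
\|u\|_{X(I)}\lesssim_E1+\|u_1\|_{X(I)}^2.
$$
\end{lemma}

\begin{proof}
Let $G_1$ be the restriction of $\nabla F(u)$ to the set where $|u_1|\ge|u_2|$,
and let $G_2:=\nabla F(u)-G_1$. Then $|G_i|\lesssim|u_i|^2|\nabla u|$ for
$i=1,2$. By Lemma~\ref{L:str}, \eqref{h1}, and H\"older's inequality,
$$
\|\nabla u\|_{L^3_{t,x}}+\|\nabla u\|_{L^2_tL^4_x}
\lesssim E^{1/2}\bigl(1+\|u_1\|_X^2\bigr)
+\|u_2\|_{L^\infty_tL^4_x}^2\|\nabla u\|_{L^2_tL^4_x}.
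$$
The left-hand side is finite, since $u$ is smooth and $I$ is compact. By Sobolev
embedding, $\|u_2\|_{L^\infty_tL^4_x}\lesssim\eta$, so the last term can be
absorbed if $\eta$ is a small enough absolute constant. Finally,
$\|u\|_X\lesssim\|\nabla u\|_{L^3_{t,x}}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:ind}]
Let $u$ be a smooth solution on a compact interval $I$ with
$E(u)\le E+\frac12\eta^2$. If $\|\nabla u(t)\|_2\le\eta$ for all $t\in I$, then
Lemma~\ref{L:abs} with $u_1=0$ gives $\|u\|_{X(I)}\lesssim_E1$, as required.

Otherwise, consider
$$
h(N):=\max_{t\in I}\|\nabla P_{>N}u(t)\|_2.
$$
This function is continuous on $(0,\infty)$, because $P_{>N}$ is continuous in
$N$ in the $L^2_x$ operator norm. It exceeds $\eta$ for small $N$, and by
\eqref{bern} it tends to zero as $N\to\infty$. Hence $h(N)=\eta$ for some $N$,
and by \eqref{scaling} we may assume $N=1$. Thus there is $t_0\in I$ with
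\begin{equation}\label{choice}
\|\nabla\ph u\|_{L^\infty_tL^2_x(I\times\R^4)}=\|\nabla\ph u(t_0)\|_2=\eta.
\end{equation}

By \eqref{drop} and \eqref{choice}, $E(\pl u(t_0))\le E$. Lemma~\ref{L:red}(i)
then provides a global smooth solution $v$ with
$$
v(t_0)=\pl u(t_0),\qquad\|v\|_{X(\R)}\le M(E).
$$
By \eqref{bern}, $\|u(t_0)-v(t_0)\|_2=\|\ph u(t_0)\|_2\lesssim_E1$. Applying
\eqref{bern} once more and then Proposition~\ref{P:stab}, we obtain
$$
\|\pl u\|_{X(I)}\lesssim\|v\|_{X(I)}+\|u-v\|_{L^3_{t,x}(I\times\R^4)}
\le\exp\bigl(C_E(1+M(E)^3)\bigr).
$$
In view of \eqref{choice}, Lemma~\ref{L:abs} applies with $u_1=\pl u$ and
$u_2=\ph u$. It bounds $\|u\|_{X(I)}$ by the right-hand side of \eqref{rec},
with a larger $C_E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The function $M$ is nondecreasing and $M(0)=0$. By Proposition~\ref{P:ind},
$M(E)$ is therefore finite for every $E$. Existence, uniqueness, and \eqref{l6}
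follow from Lemma~\ref{L:red}(ii) with $E=E(u_0)+1$.

For the size of the bound, let $b_k:=M(k\eta^2/2)+k+b_0$, where $b_0$ is a large
absolute constant. Since $C_E$ is polynomial in $E$, \eqref{rec} gives
$b_{k+1}\le\exp(b_k^{\,C})\le\exp\exp b_k$. Energy $E$ is reached after $O(1+E)$
steps, so $M(E)$, and with it $C(E)$, is at most a tower of exponentials of
height $O(1+E)$.
\end{proof}

\section{Remarks}

Scattering follows in the usual way. By Lemma~\ref{L:red}(ii) and \eqref{h1},
the solution in Theorem~\ref{main} has $\nabla F(u)\in L^{3/2}_{t,x}(\R\times\R^4)$.
For $s<t$, Duhamel's formula and Lemma~\ref{L:str} give
$$
\|e^{-it\Delta}u(t)-e^{-is\Delta}u(s)\|_{\dot H^1_x}
\lesssim\|\nabla F(u)\|_{L^{3/2}_{t,x}([s,t]\times\R^4)}.
$$
Hence there are $u_\pm\in\dot H^1_x$ with
$\|u(t)-e^{it\Delta}u_\pm\|_{\dot H^1_x}\to0$ as $t\to\pm\infty$.

Regularity also persists uniformly in time. For $s\ge1$, the proof of
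Lemma~\ref{L:red}(i) with $H^s_x$ in place of $H^3_x$ gives
$\|u\|_{L^\infty_tH^s_x}\le C(E(u_0),s)\|u_0\|_{H^s_x}$ for smooth solutions.
The bound extends to all $u_0\in H^s_x$ by approximation.

We close by comparing bounds. In arrow notation, Theorem~\ref{main} gives
$$
C(E)\le2\uparrow\uparrow\lceil C(1+E)\rceil,
$$
while the bound in \cite{RV} is $C\uparrow\uparrow\uparrow\uparrow CE^C$. The
improvement arises because the step $\eta^2/2$ does not depend on $M(E)$. Each
step still costs an exponential, through Proposition~\ref{P:stab}, so our bound
remains much larger than the exponential one obtained in \cite{T05} for radial
data.

\end{document}
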